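\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\title{When can negative pinching be improved?
\footnote{Keywords: negative curvature, pinching, quasiisometry, horosphere, Monge--Amp\`ere equation.
Mathematics Subject Classification: 53C20, 53C23, 53C30, 37D20.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{lemme}{Lemma}
\newtheorem{prop}[lemme]{Proposition}
\newtheorem{cor}[lemme]{Corollary}
\newtheorem{defi}[lemme]{Definition}
\newtheorem{exemple}[lemme]{Example}
\def\preuve{\par\medskip\noindent{\bf Proof.}\hskip1em}
\def\qed{~q.e.d.\par\medskip}
\def\R{{\bf R}}
\def\e{\varepsilon}
\def\sG{{\bf s}}
\def\eG{{\bf e}}
\def\vol{{\rm vol}\,}
\def\dist{{\rm dist}}

\begin{document}
\maketitle

\begin{quote}
{\small ABSTRACT. Using $L^p$-cohomology, Pansu found solvable Lie groups whose negative curvature pinching cannot be improved by a quasiisometry. We show that these groups are the only obstruction. A pinched Hadamard manifold of bounded geometry and non-constant curvature is bi-Lipschitz to a strictly better pinched manifold, unless one of Pansu's examples with the same pinching is a pointed limit of it. In particular, the pinching of the universal cover of a closed manifold can always be improved, unless the curvature is constant.}
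\end{quote}

\section{Introduction}

\subsection{Motivation: improving the pinching}

Let $-1\le\delta<0$. A Hadamard manifold is \emph{$\delta$-pinched} if, after rescaling, its sectional curvature lies in $[-1,\delta]$. The smaller $\delta$ is, the closer the curvature is to being constant. The following problem, which goes back to M.~Gromov \cite{G} for symmetric spaces, is the starting point of \cite{P1}.

\bigskip
{\bf Question}. {\em Which $\delta$-pinched Hadamard manifolds are quasiisometric to a $\delta'$-pinched one with $\delta'<\delta$?}
\bigskip

We answer it for all manifolds of \emph{bounded geometry}, meaning that every covariant derivative of the curvature tensor is bounded. Here is a special case.

\begin{theo}\label{closed}
Let $M$ be the universal cover of a closed manifold of dimension at least $3$. If $M$ is $\delta$-pinched with $-1<\delta<0$, then $M$ carries a metric which is bi-Lipschitz to the given one and $\delta'$-pinched for some $\delta'<\delta$.
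\end{theo}

The new metric is not invariant under the covering group, and in general it cannot be. Compact quotients of the rank one symmetric spaces of non-constant curvature admit no metric pinched better than $-\frac14$, by work of M.~Ville \cite{V}, L.~Hern\'andez \cite{Hz}, S.T.~Yau and F.~Zheng \cite{YZ}, N.~Mok, Y.T.~Siu and S.K.~Yeung \cite{MSY}, and J.~Jost and S.T.~Yau \cite{JY}. For left-invariant metrics on solvable groups, optimal pinching has been studied by P.~Eberlein and J.~Heber \cite{EH} and by B.~Healy \cite{He}.

\subsection{The known obstruction}

Let $2\le\mu\le n-1$ and $-1<\delta<0$. Denote by $G_{\mu,n,\delta}$ the space $\R\times\R^{\mu-1}\times\R^{n-\mu}$ with the metric
$$dt^2+e^{2t}dx^2+e^{2t\sqrt{-\delta}}dy^2 .$$
It is a solvable Lie group with a left-invariant metric, and its curvature takes all values in $[-1,\delta]$. By computing torsion in $L^p$-cohomology, P.~Pansu proved the following.

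\medskip\noindent{\bf Pansu's theorem} \cite[Th\'eor\`eme B]{P1}. {\em No $\delta'$-pinched Hadamard manifold with $\delta'<\delta$ is quasiisometric to $G_{\mu,n,\delta}$.}

\subsection{The converse}

A \emph{limit} of $M$ is a manifold to which $(M,p_j)$ converges in the pointed $C^\infty$ topology, for some sequence $p_j\in M$. If the isometry group of $M$ is cocompact, the only limit of $M$ is $M$.

\medskip\noindent{\bf Theorem A.} {\em Let $M$ be a $\delta$-pinched Hadamard manifold of bounded geometry and dimension $n\ge3$, with $-1<\delta<0$.
\begin{enumerate}
\item If some $G_{\mu,n,\delta}$ is, up to scale, a limit of $M$, then no $\delta'$-pinched Hadamard manifold with $\delta'<\delta$ is quasiisometric to $M$.
\item Otherwise, $M$ carries a metric of bounded geometry which is bi-Lipschitz to the given one and $\delta'$-pinched for some $\delta'<\delta$.
\end{enumerate}}

The first part follows quickly from Pansu's theorem. The second is the main result. Since it applies again to the new metric, it decides when a best metric exists. Let $\delta_{qi}(M)$ be the infimum of the $\delta$ such that $M$ is quasiisometric to a $\delta$-pinched Hadamard manifold.

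\medskip\noindent{\bf Theorem B.} {\em Let $M$ be a negatively curved Hadamard manifold of dimension $n\ge3$ with cocompact isometry group. The infimum $\delta_{qi}(M)$ is attained by a manifold of bounded geometry if and only if $M$ is quasiisometric to $\R H^n$ or to some $G_{\mu,n,\delta}$. If $M$ covers a closed manifold, this happens only when $M$ is quasiisometric to $\R H^n$.}

\subsection{The case of homogeneous spaces}

Theorem A has the following immediate consequence.

\begin{cor}\label{hom}
The pinching of a negatively curved homogeneous space of dimension at least $3$ is optimal in its quasiisometry class if and only if the space is homothetic to $\R H^n$ or to some $G_{\mu,n,\delta}$.
\end{cor}

In particular, $-\frac14$ is not the optimal pinching of the complex, quaternionic or octonionic hyperbolic spaces, a problem left open in \cite{P1}. For the complex hyperbolic plane, this contradicts the optimality statement of the preprint \cite{P2}. We do not use that preprint, and we do not claim to locate the step at which its argument fails.

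\subsection{Open problems}

The proof uses compactness and does not give the value of $\delta_{qi}(M)$. We also do not know whether Theorem A remains true, with a weaker notion of limit, when only the curvature itself is bounded.

\subsection{Method}

Normalize the curvature to lie in $[-b^2,-1]$. As in \cite{P1}, we study the flow that carries horospheres to concentric horospheres. In time $T$ it stretches vectors by factors between $e^T$ and $e^{bT}$. We modify it by diffeomorphisms of the horospheres. Each modification loses a bounded factor in these two estimates. The aim is to gain an arbitrarily large factor, at every point, in one estimate or the other. This is enough to build a better pinched metric (Section \ref{flow}).

In Section \ref{most} the gain is obtained outside a set of small measure. Where the differential has a singular value far from both $e^T$ and $e^{bT}$, we rotate inside small boxes so that the slow directions borrow from it. If only the two extreme rates occur on large regions, some limit of $M$ is a solvable group. It is either one of Pansu's examples or an extension of a two-step nilpotent group. In the second case we bend the fastest direction into helices.

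In Section \ref{all} the exceptional set is removed. A random perturbation makes it meet every fast curve in a set of small length. The gradient of a convex solution of a Monge--Amp\`ere equation then enlarges it in the source. This lowers one of the large singular values and hardly affects the small ones. We conclude by induction on the number of large singular values.

Several ingredients have antecedents. Mixing exponents by local rotations is an idea of R.~Ma\~n\'e and J.~Bochi \cite{Bo}. Helices go back to J.~Nash \cite{N}; see S.~Wenger and R.~Young \cite{WY} and A.~Schikorra \cite{S} for the flexibility of H\"older maps to Heisenberg groups. Expanding a set of small measure while compressing little elsewhere is in the spirit of G.~Alberti, M.~Cs\"ornyei and D.~Preiss \cite{ACP} and of J.~Fischer and O.~Kneuss \cite{FK}. Computing the curvature after enlarging the horospheres is a device also used by I.~Belegradek and V.~Kapovitch \cite{BK}.

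\section{From the horospherical flow to curvature}\label{flow}

Until the end of Section \ref{all}, $M$ is a Hadamard manifold of bounded geometry and dimension $n=d+1\ge3$, with curvature in $[-b^2,-1]$, where $b>1$. In this normalization, Pansu's examples are the \emph{models}
$$dt^2+e^{2t}dx^2+e^{2bt}dy^2,\qquad x\in\R^{d-k},\ y\in\R^k,\quad 1\le k\le d-1 .$$
The singular values of a linear map are written $\sigma_1\ge\dots\ge\sigma_d$, and $\sigma_{d+1}=0$.

\subsection{Busemann functions}

Fix a Busemann function $\beta$. Let $\phi_t$ be the flow of $\nabla\beta$, let $S_t=\beta^{-1}(t)$, and let $U$ be the second fundamental form of these horospheres. Then $1\le U\le b$, see \cite{HI}.

All derivatives of $\beta$ of positive order are bounded. Indeed, differentiate the eikonal equation of a distance function $m$ times. The tangential components of the $m$-th derivative satisfy a linear equation along radial geodesics, which is damped because $U\ge1$. Its source, like the other components, involves only lower derivatives and the curvature. One concludes by induction, and lets the centre go to infinity.

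So the $S_t$, with their induced metrics, are complete, diffeomorphic to $\R^d$, and of uniformly bounded geometry, with injectivity radius bounded below. Balls and distances in a horosphere are intrinsic unless otherwise stated. For $t\ge0$, the restriction of $\phi_t$ to a horosphere satisfies
\begin{equation}\label{rates}
e^t|v|\le|D\phi_t\,v|\le e^{bt}|v|,\qquad \|\nabla D\phi_t\|\le Ce^{2bt}.
\end{equation}
The second inequality follows from the chain rule. The logarithm of the Jacobian is the integral of ${\rm tr}\,U$, and backward orbits approach each other exponentially. Hence
\begin{equation}\label{distortion}
{\rm Jac}\,\phi_{-t}(x)\le e^{C\,\dist(x,y)}\,{\rm Jac}\,\phi_{-t}(y)
\end{equation}
for $x,y$ on the same horosphere and all $t\ge0$.

\subsection{Modified flows}

\begin{defi}
A family of diffeomorphisms $\Psi_t$ of the $S_t$ is \emph{bounded} if they are the time one maps of time-dependent vector fields which are bounded, with all their derivatives, uniformly in $t$. No continuity in $t$ is required. A \emph{modified flow of length $T$} is a family $G$ of maps $\phi_T\circ\Psi_t:S_t\to S_{t+T}$ with $(\Psi_t)$ bounded. We put
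$$P_G=e^{-bT}DG,\qquad Q_G=e^{T}(DG)^{-1}.$$
The \emph{loss} of $G$ is the supremum of $\max(\|P_G\|,\|Q_G\|)$. On the source of $G$ we consider the functions
$$\sG_G=\|P_G\|\,\|Q_G\|,\qquad 
\eG_G=\max_{1\le k\le d-1}\|{\textstyle\bigwedge^k}P_G\|\,\|{\textstyle\bigwedge^{d-k}}Q_G\| .$$
\end{defi}

Modified flows can be composed, and the loss, $\sG$ and $\eG$ are submultiplicative. All three are at most $1$ for $\phi_T$. We shall describe each construction for $t=0$ only. The constants will not depend on the starting level.

\begin{exemple}
In a model, $\phi_T$ has $\sG=\eG=1$ for all $T$.
\end{exemple}

In general, a small $\sG$ means that one of the two extreme rates is missed by a large factor. A small $\eG$ means that the singular values do not split into a group near $e^{bT}$ and a group near $e^T$.

\subsection{Construction of the metric}

\begin{prop}\label{metric}
Suppose that some modified flow $G$ satisfies $\sup\|P_G\|\,\|Q_G\|^b<1$. Then $M$ carries a metric of bounded geometry, bi-Lipschitz to the given one, which is $\delta'$-pinched for some $\delta'<-b^{-2}$.
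\end{prop}

\preuve
We may assume that the length $T$ is at least $1$. The hypothesis says that $\sigma_1(DG)\le c\,\sigma_d(DG)^b$ with $c<1$. So $\sigma_d(DG)\ge c^{-1/(b-1)}>1$. Since $DG$ is bounded and uniformly continuous, there are $\gamma\in\,]1,b[$ and smooth functions $\bar a$ on the $S_{jT}$, $j\in{\bf Z}$, with bounded derivatives, such that
$$\gamma^{-1}\log\sigma_1(DG)\le\bar a\le\log\sigma_d(DG).$$

{\em A new time function.} Spread the isotopies over the slabs between consecutive $S_{jT}$. This gives a vector field $Y$ on $M$, bounded with all its derivatives, such that $d\beta(Y)=1$ and its flow $\psi_t$ induces $G$ from $S_{jT}$ to $S_{(j+1)T}$. Choose a function $a$ on $M$, bounded with all its derivatives and with positive infimum, whose integral along the orbit from $x\in S_{jT}$ to $S_{(j+1)T}$ equals $\bar a(x)$.

Fix one orbit, and let $x^*$ be its point on the horosphere of $x$. Put
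$$\tau(x)=\int_0^{\beta(x)}a\big(\psi_{t-\beta(x)}x^*\big)\,dt+\int_{-\infty}^0\big(a(\psi_tx)-a(\psi_tx^*)\big)\,dt .$$
As $t\to-\infty$, $\psi_t$ contracts horospheres exponentially, and so all its derivatives along horospheres decay exponentially. Therefore $\tau$ is smooth, $Y\tau=a$, and the derivatives of $\tau$ of positive order are bounded.

The flow of $Y/a$ identifies $M$ with $\R\times\Sigma$, the first coordinate being $\tau$. Let $g_\tau$ be the induced metrics on $\Sigma$. The metric of $M$ is bi-Lipschitz to $d\tau^2+g_\tau$. The tangent spaces to the horospheres and to the levels of $\tau$ are both uniformly identified with $TM/\R Y$. By the choice of $a$, it follows that for $u\ge0$
$$C^{-1}e^{2u}g_\tau\le g_{\tau+u}\le Ce^{2\gamma u}g_\tau .$$

{\em Interpolation.} Let $\e$ be small, then $L$ large. Write
$$g_{(j+1)L}=g_{jL}(e^{2LW_j}\cdot,\cdot),$$
where $W_j$ is symmetric, with spectrum in $[1-\e,\gamma+\e]$. Choose $\zeta:[0,L]\to[0,1+\e]$, vanishing near the endpoints, with $\int\zeta=L$ and $|\zeta'|\le\e$. For $\tau\in[jL,(j+1)L]$ put
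$$V(\tau)=1+\zeta(\tau-jL)(W_j-1),\qquad h_\tau=g_{jL}\big(e^{2\int_{jL}^\tau V}\cdot,\cdot\big).$$
The family $h_\tau$ is smooth, uniformly equivalent to $g_\tau$, and of uniformly bounded geometry.

Consider the metric $d\tau^2+\Lambda^2h_\tau$. The levels of $\tau$ have second fundamental form $V$. Its eigenvalues $v_i$ lie in $[1-O(\e),\gamma+O(\e)]$, and its normal derivative is $O(\e)$. As $\Lambda\to\infty$, the intrinsic curvature of the levels and the tangential derivatives of $V$ tend to $0$ uniformly. Take $\Lambda$ large. By the Gauss, Codazzi and Riccati equations, the curvature operator is within $O(\e)$ of a diagonal operator with entries $-v_i^2$ and $-v_iv_j$. So the sectional curvature lies in $[-\gamma^2-O(\e),-1+O(\e)]$.\qed

\section{A gain outside a set of small measure}\label{most}

Say that a subset of a horosphere is \emph{$\e$-thin} if it meets each unit ball in a set of volume at most $\e$.

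\subsection{Limits with two exponents}

Pull back the metric and the function $\beta-\beta(p)$ to $\R^n$ by $\exp_p$, for all $p\in M$ and all orthonormal frames. Let $\mathcal L$ be the closure of this set of pairs in $C^\infty_{loc}$. It is compact. Its elements are limits of $M$, each equipped with a function $\beta$ satisfying the same bounds as above.

Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $U$. The function
$$f=\min_{1\le k\le d-1}\Big(\sum_{i\le k}(b-\lambda_i)+\sum_{i>k}(\lambda_i-1)\Big)$$
is nonnegative, bounded and Lipschitz. It vanishes exactly where the spectrum of $U$ is $\{1,b\}$. The logarithmic growth rate of a $k$-volume along the flow is at most $\lambda_1+\dots+\lambda_k$. That of a $(d-k)$-volume is at least $\lambda_{k+1}+\dots+\lambda_d$. Therefore
\begin{equation}\label{defect}
\eG_{\phi_T}(x)\le\exp\Big(-\int_0^Tf(\phi_tx)\,dt\Big).
\end{equation}
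Let $\mathcal L_0\subset\mathcal L$ be the compact set of limits on which $f\equiv0$.

\begin{lemme}\label{structure}
An element of $\mathcal L_0$ is isometric to $\R\times N$ with the metric $dt^2+e^{2t}h_1+e^{2bt}h_2$, and $\beta=t$. Here $N$ is a simply connected Lie group with Lie algebra $E_1\oplus E_2$, where $E_1,E_2\ne0$, and $h_i$ is a left-invariant metric on $E_i$. One has $[E_1,E_1]\subset E_2$, and $E_2$ is central. Either $N$ is abelian and the limit is a model, or $b=2$.
\end{lemme}

\preuve
Let $E_1$ and $E_2$ be the eigenbundles of $U$ for $1$ and $b$, with projections $\pi_1,\pi_2$. The derivative $U'$ along the flow exchanges $E_1$ and $E_2$. By the Riccati equation and the upper curvature bound, $U'+U^2-1\ge0$. The diagonal block of this operator on $E_1$ is zero, so its off-diagonal blocks vanish. Thus $U'=0$. The flow preserves the splitting, and the induced metrics are $g_t=e^{2t}h_1+e^{2bt}h_2$ on $S_0$.

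There is a unique connection $\bar\nabla$ on $S_0$ which preserves each $(E_i,h_i)$ and whose torsion $\mathcal T$ satisfies the following, for $i\ne j$:
$$\pi_i\mathcal T(E_i,E_i)=0,\qquad \pi_i\mathcal T(Z,\cdot)|_{E_i}\ \hbox{ is symmetric for }Z\in E_j .$$
Indeed, the Koszul formula determines the derivatives of sections of $E_i$ along $E_i$. Their derivative along $Z\in E_j$ is $\pi_i[Z,\cdot]$, plus the symmetric term imposed by compatibility with $h_i$.

These conditions do not change when the $h_i$ are multiplied by constants. So $\bar\nabla$ is the same for all the $g_t$. By bounded geometry, the $g_t$-norms of $\mathcal T$, of $\bar\nabla\mathcal T$ and of the curvature of $\bar\nabla$ are bounded for $t\in\R$.

Put $w_1=1$ and $w_2=b$. The norm of a component $E_{i_1}\otimes\dots\otimes E_{i_m}\to E_j$ of a tensor is proportional to $\exp t(w_j-\sum w_{i_l})$. So this component vanishes unless $w_j=\sum w_{i_l}$. The curvature preserves each $E_i$, hence is zero. The only possible component of $\mathcal T$ is $E_1\otimes E_1\to E_2$, and it requires $b=2$. Then $\bar\nabla\mathcal T=0$ for the same reason.

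As $S_0$ is complete and simply connected, it has a global parallel orthonormal frame, made of complete vector fields with constant structure coefficients. This is the required group structure.\qed

{\em In the rest of Section \ref{most}, we assume that no model is a limit of $M$.} By compactness of $\mathcal L_0$, the norms of the brackets in Lemma \ref{structure} then lie between two positive constants.

\subsection{Helices}

Let $N$ be one of these groups. In exponential coordinates $(x,z)\in E_1\times E_2$, the left-invariant projections are
$$\pi_1=dx,\qquad \pi_2=dz-\tfrac12[x,dx].$$
On the tube $|x|\le1$, the left-invariant metric is uniformly equivalent to the Euclidean one.

\begin{lemme}\label{helix}
There is a constant $K$, independent of the element of $\mathcal L_0$, with the following property. For each small $\e>0$ there are compact sets $\Omega'\subset\Omega\subset N$ with $\vol(\Omega\setminus\Omega')\le2d\e\,\vol\Omega$, and a diffeomorphism $\psi$ isotopic to the identity with support in $\Omega$, such that
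$$\|\pi_2\,D\psi\,\pi_2\|\le K,\qquad\|\pi_1\,D\psi^{-1}\pi_1\|\le K$$
everywhere, and $\pi_2D\psi:E_2\to E_2$ is singular at each point of $\Omega'$.
\end{lemme}

\preuve
Choose unit vectors $X,Y\in E_1$ such that $Z=[X,Y]$ has maximal norm. Put
$$s(z)=\frac{\langle z,Z\rangle}{|Z|^2},\qquad v(s)=\tfrac12(\cos 8s\;X+\sin 8s\;Y),$$
so that $[v,v']=2Z$. For $u\in[0,1]$, let
$$\eta_u(x,z)=\Big(x+u\,v(s(z)),\ z+\tfrac u2[x,v(s(z))]\Big).$$
A direct computation gives
$$\pi_2D\eta_u(Z)=Z-\tfrac{u^2}2[v,v']=(1-u^2)Z .$$
Thus $D\eta_1(Z)\in E_1$ everywhere.

The Jacobian of $\eta_u$ along $\{x=0\}$ is $1+u^2$. Two points of $\{|x|\le2\rho\}$ with the same image are at distance $O(\rho)$. So there is a uniform $\rho<\frac14$ such that every $\eta_u$ embeds $\{|x|\le2\rho\}$ in $\{|x|<1\}$. Cut off the velocity field of this isotopy outside the image of $\{|x|\le\rho\}$. We get a time-dependent vector field supported in $\{|x|<1\}$, with uniformly bounded derivatives, whose flow is $\eta_u$ on $\{|x|\le\rho\}$.

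Let $\Lambda$ be large. Let $\zeta(z)\in[0,1]$ equal $1$ for $|z|\le(1-\e)\Lambda$, be supported in $|z|<\Lambda$, and satisfy $|d\zeta|\le2/(\e\Lambda)$. Multiply the vector field by $\zeta$, and let $\eta$ be the time one map. Then $D\eta$ and $D\eta^{-1}$ are bounded independently of $\e$. Also $\eta=\eta_1$ near the set where $|x|\le\rho$ and $|z|\le(1-2\e)\Lambda$, after decreasing $\rho$ slightly.

Next, let $c$ be a radial diffeomorphism of the unit ball of $E_1$. We take it equal to $x\mapsto\rho x$ for $|x|\le1-\e$, equal to the identity near the boundary, and with radial derivative at least $\rho$. The diffeomorphisms $c_u=(1-u)\,{\rm id}+uc$ have $\rho^{-1}$-Lipschitz inverses. Put
$$\kappa(x,z)=(c_{\zeta(z)}(x),z).$$
The differential of $\kappa$ is large when $\e$ is small. However, once $\Lambda$ is large enough, $D\kappa|_{E_2}$ and $\pi_1D\kappa^{-1}$ are bounded independently of $\e$.

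Hence $\psi=\eta\circ\kappa$ satisfies both bounds. Take
$$\Omega=\{|x|\le1,\ |z|\le\Lambda\},\qquad\Omega'=\{|x|\le1-\e,\ |z|\le(1-2\e)\Lambda\}.$$
On $\Omega'$ we have $D\kappa(Z)=Z$, and so $D\psi(Z)\in E_1$.\qed

We now transfer these maps to $M$.

\begin{defi}
A \emph{$(K,\e,R)$-twist} at $y\in S_t$ consists of sets $\Omega'\subset\Omega\subset\Omega^+$ in the open ball $B(y,R)\subset S_t$, and a diffeomorphism $\psi$ of $S_t$, isotopic to the identity with support in $\Omega$, such that
\begin{enumerate}
\item $\vol\Omega\ge1/R$, and $\Omega^+$ contains the $1/R$-neighbourhood of $\Omega$;
\item $\vol\phi_{-u}(\Omega^+\setminus\Omega')\le\e\,\vol\phi_{-u}(\Omega)$ for all $u\ge0$;
\item for $u,u'\ge R$, the map $\phi_{u'}\circ\psi\circ\phi_u$ has loss at most $K$, and satisfies $\eG\le\e$ on $\phi_{-u}(\Omega')$.
\end{enumerate}
\end{defi}

\begin{lemme}\label{alternative}
There is $K\ge1$ such that for each $\e>0$ there are $R,c>0$ with the following property. At each point $y\in M$,
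\begin{enumerate}
\item[(a)] either $f\ge c$ at some point within distance $R$ of $y$ in $M$,
\item[(b)] or there is a $(K,\e,R)$-twist, whose isotopy has all its derivatives bounded independently of $y$.
\end{enumerate}
\end{lemme}

\preuve
Consider an element of $\mathcal L_0$, so that $b=2$, and a map $\psi$ from Lemma \ref{helix} with a much smaller $\e$. In left-invariant frames, $D\phi_w=e^w\pi_1+e^{2w}\pi_2$. As $w\to\infty$, the tensors $P$ and $Q$ of $\phi_w\circ\psi\circ\phi_w$ therefore converge uniformly to $\pi_2D\psi\,\pi_2$ and $\pi_1D\psi^{-1}\pi_1$.

On $\Omega'$, the first limit has rank less than $\dim E_2$, and the second has rank at most $\dim E_1$. So for each $k$, either $\bigwedge^kP$ or $\bigwedge^{d-k}Q$ tends to $0$ there. Fix $w$ so large that the loss is at most $2K$ and $\eG\le\e/2$ on $\phi_{-w}(\Omega')$. Let $\Omega^+$ be a very small neighbourhood of $\Omega$. We may also assume that $\phi_{-w}(\Omega^+)$ has diameter less than $1$.

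Suppose that $(M,y)$ is close enough to this element in $\mathcal L$. Identify the two spaces by their exponential maps and project along the flow. This embeds a neighbourhood of $\Omega^+$ in the horosphere of $y$, with uniform bounds on all derivatives. The metrics $g_t$, for $|t|\le w$, correspond up to an arbitrarily small error.

Transport $\psi$ by this embedding. Property 3 holds, with constant $3K$, for $u=u'=w$. It holds for larger times by submultiplicativity. For $u\le w$ the Jacobian of $\phi_{-u}$ is almost constant on $\Omega^+$. For $u\ge w$ it varies by a bounded factor, by (\ref{distortion}). This gives property 2.

Finitely many such neighbourhoods cover $\mathcal L_0$. The complement of their union is a compact subset of $\mathcal L$, on each element of which $f\not\equiv0$. There, (a) holds with uniform $R$ and $c$.\qed

\subsection{Placing the twists}

\begin{prop}\label{esmall}
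There is $K$ such that, for each $\e>0$, some modified flow $G$ has loss at most $K$ and $\{\eG_G>\e\}$ is $\e$-thin.
\end{prop}

\preuve
Let $K,R,c$ be given by Lemma \ref{alternative}. Take $L$ large compared with $R$. Put $t_i=iL$ for $1\le i\le m$, and $T=(m+1)L$. The integer $m$ will be chosen last. The \emph{footprint} of a subset of $M$ is its projection to $S_0$ along the flow.

We choose twists by induction on $i$. Consider the points of $S_{t_i}$ which satisfy (b) and whose footprints lie outside the footprints of all the sets $\Omega^+$ chosen earlier. Take a maximal $2R$-separated family of such points, and a twist at each of them.

Since $e^L/R>R$, the footprints of all the chosen sets $\Omega$ are pairwise disjoint. Let $G:S_0\to S_T$ be obtained from $\phi_T$ by inserting all these twists at their levels. It is a modified flow. Each orbit meets at most one twist, so the loss is at most $K$. Also $\eG_G\le\e$ on the footprints of the sets $\Omega'$.

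Let $B\subset S_0$ be a unit ball, and $B^+$ the concentric ball of radius $2$. The footprints of the sets $\Omega^+\setminus\Omega'$ meet $B$ in a set of volume at most $\e\,\vol B^+$. Put
$$\nu(\phi_tx)=\int_0^tf(\phi_ux)\,du\qquad(x\in S_0,\ t\ge0).$$
By (\ref{rates}), $\nu$ is Lipschitz. Let $E$ be the set of $x\in B$ which lie outside the footprints of all the $\Omega^+$ and satisfy $\nu(\phi_Tx)\le\log(1/\e)$. In view of (\ref{defect}), it remains to show that $\vol E$ is small.

Below, constants may depend on $\e$ but not on $m$. For each $i$, split $E$ into $E_i^a$ and $E_i^b$, according to whether $\phi_{t_i}x$ satisfies (a) or not.

Every point of $\phi_{t_i}(E_i^b)$ is within $2R$ of the centre of a twist chosen at time $t_i$. By (\ref{distortion}), $\vol E_i^b$ is at most $C$ times the total volume of the footprints of the corresponding sets $\Omega$. These footprints are disjoint and lie in $B^+$. So
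$$\sum_i\vol E_i^b\le C .$$

Let $\rm m$ be the measure on $M\simeq S_0\times\R$ which is the product of the volume of $S_0$ and $dt$. Choose in $\phi_{t_i}(E_i^a)$ a maximal family which is $(2R+3)$-separated in $M$. Within distance $R+1$ of each point of this family there is a ball of $M$, of fixed radius, on which $f\ge c/2$. On this ball $\nu\le C$, because $\nu$ is Lipschitz.

These balls are disjoint, also for different $i$, and their footprints lie in $B^+$. By (\ref{distortion}), $\vol E_i^a$ is at most $C$ times the total $\rm m$-measure of the balls attached to $i$. Since $f$ is the derivative of $\nu$ along orbits,
$$\sum_i\vol E_i^a\le C\int_{B^+}\int_{\{t\ge0\,:\,\nu(\phi_tx)\le C\}}f(\phi_tx)\,dt\,dx\le C .$$

Hence $m\,\vol E\le C$, and $\vol E\le\e$ for $m$ large. So $\{\eG_G>\e\}$ is $C_0\e$-thin, with $C_0$ independent of $\e$. Replace $\e$ by $\e/C_0$.\qed

\subsection{Using an intermediate singular value}

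\begin{lemme}\label{rotate}
For each $K\ge1$ there is $K_1$ such that, for each $\e>0$, there is $\Lambda$ with the following property. Let $A,B>0$. Let $D$ be a diagonal $d\times d$ matrix with entries in $[A/K,KB]$, one of which lies in $[\Lambda A,B/\Lambda]$. Then there is a diffeomorphism $\psi$ of the unit cube, isotopic to the identity with compact support in its interior, such that the singular values of $D\circ D\psi$ lie in $[A/K_1,K_1B]$ everywhere, and are at least $A/\e$ outside a set of volume $\e$.
\end{lemme}

\preuve
Let $\e'\ll\e$, and let $\mathcal R$ be the rotation of the plane by $\pi/2$. There is a compactly supported isotopy $\rho_u$ of $]-1,1[^2$ such that
$$\rho_0={\rm id},\qquad\rho_1=\tfrac14\mathcal R\ \hbox{ on }[-1+\e',1-\e']^2,\qquad\|D\rho_u^{-1}\|\le K_0,$$
where $K_0$ is an absolute constant. To get it, first contract both coordinates by one-dimensional maps of slope at least $\frac14$. Then apply a fixed isotopy, supported in the unit disc, which rotates the disc of radius $\frac12$.

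Put $\tau=4K/\e$ and $\Delta={\rm diag}(1,\tau)$. Let $\sigma<A/\e$ be an entry of $D$, and let $\sigma'$ be the intermediate entry. For $\Lambda$ large, $\sigma'\ge\tau^2\sigma$. In the plane of these two coordinates, consider the maps $\Delta^{-1}\rho_u\Delta$, and let
$$D_u={\rm diag}(\sigma,\sigma')\,\Delta^{-1}D\rho_u\,\Delta .$$
Since $\|\Delta\,{\rm diag}(\sigma,\sigma')^{-1}\|=1/\sigma$, we have, for $\Lambda$ large,
$$\|D_u^{-1}\|\le K_0/\sigma,\qquad\|D_u\|\le\sigma'\tau\|D\rho_u\|\le B .$$
On most of the rectangle $\Delta^{-1}(]-1,1[^2)$, the map $D_1$ is constant. It has orthogonal columns, of lengths $\sigma\tau/4\ge A/\e$ and $\sigma'/4\tau$.

Now take the product of this rectangle with a very large cube in the other $d-2$ coordinates. Let $u$ depend slowly on these coordinates, with $u=0$ near the boundary and $u=1$ on most of the cube. We get a compactly supported diffeomorphism of a box. Its differential is block diagonal up to an arbitrarily small error. So its composite with $D$ has singular values in $[A/(2K_0K),2KB]$.

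On a sub-box of relative volume $1-O(\e')$, this composite is affine, with orthogonal columns. The values $\sigma$ and $\sigma'$ have been replaced by $\sigma\tau/4$ and $\sigma'/4\tau$, and the others are unchanged. Fill most of the unit cube with small homothetic copies of this box.

Repeat the construction inside the sub-boxes, with the next entry smaller than $A/\e$. At most $d-1$ steps are needed. For $\Lambda$ large, the intermediate value stays above $\tau^2A/\e$ throughout. Each step starts from a matrix with singular values in $[A/K,KB]$, so the losses do not accumulate, and $K_1=2K_0K$ works.\qed

\begin{prop}\label{ssmall}
There is $K$ such that, for each $\e>0$, some modified flow $H$ has loss at most $K$ and $\{\sG_H>\e\}$ is $\e$-thin.
\end{prop}

\preuve
Let $K$ be as in Proposition \ref{esmall}. Let $\Lambda>K/\e$ be as in Lemma \ref{rotate}. Take $G$ of loss at most $K$ such that $\{\eG_G\ge\frac12\Lambda^{-d}\}$ is $\e$-thin. Let $T$ be its length, $A=e^T$ and $B=e^{bT}$. Prolonging $G$ by the flow, we may assume that $B>\Lambda^2A$.

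Suppose that $\sG_G(x)>\e$ and $\eG_G(x)<\Lambda^{-d}$. We claim that $DG(x)$ has a singular value in $[\Lambda A,B/\Lambda]$. The first inequality gives $\sigma_1>B/\Lambda$ and $\sigma_d<\Lambda A$. If the claim failed, then for some $1\le k\le d-1$ the first $k$ singular values would exceed $B/\Lambda$, and the others would be less than $\Lambda A$. This gives $\eG_G(x)\ge\Lambda^{-d}$, a contradiction.

So Lemma \ref{rotate} applies to $DG(x)$, written in suitable orthonormal frames. These matrices stay in a compact set. The conclusions of the lemma persist, with $K_1$ and $\e$ doubled, under small perturbations of the matrix and of the metrics. Hence finitely many maps $\psi$ suffice.

Cover $S_0$, up to an $\e$-thin set, by disjoint coordinate cubes of a fixed very small size. On each of them the metric and $DG$ are almost constant. Consider a cube whose centre satisfies the two inequalities above. Fill all but a fraction $\e$ of it with equal smaller cubes, whose edges follow the singular directions, and put a rescaled copy of $\psi$ in each.

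This defines a bounded diffeomorphism $\Psi$. The modified flow $H=G\circ\Psi$ has loss at most $2K_1$. It satisfies $\sG_H\le C\e$ outside a $C\e$-thin set, with $C$ independent of $\e$.\qed

\section{A gain at every point}\label{all}

In this section we assume only the conclusion of Proposition \ref{ssmall}.

\subsection{A random perturbation}

A thin set may contain whole curves along which the flow expands at the maximal rate. A small perturbation removes this possibility. Distances between unit vectors are measured in the unit tangent bundle.

\begin{lemme}\label{kick}
There is $C_0$, depending only on $M$, with the following property. Let $H$ be a modified flow such that $\{\sG_H>\e\}$ is $\e$-thin. Let $L$ be large enough, and put $r=L^2e^{-bL}$. Then there is a bounded diffeomorphism $\kappa$ of $S_L$, with $\|D\kappa^{\pm1}\|\le2$, for which the following holds. Call a unit vector $v\in T_yS_0$ \emph{bad} if
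$$|D\phi_L\,v|>2\e e^{bL}\qquad\hbox{and}\qquad\sG_H(\kappa\phi_Ly)>2\e .$$
For every unit speed geodesic $c:[-r,r]\to S_0$, the set of $u$ such that $c'(u)$ is within $r^{3/2}$ of a bad vector has measure at most $C_0\e r$.
\end{lemme}

\preuve
Choose a net $(y_\alpha)$ in $S_L$ and cut-off functions $\chi_\alpha$ with uniformly bounded derivatives. We ask that their supports lie in normal balls $B(y_\alpha,\rho_0)$, with $\rho_0\le\frac12$, of bounded multiplicity, and that the sets $\{\chi_\alpha=1\}$ cover $S_L$.

Let $\omega_\alpha$ be independent random vectors, uniformly distributed in a ball of fixed small radius in $T_{y_\alpha}S_L$. Extend them by radial parallel transport, and put
$$\kappa(y)=\exp_y\Big(\sum_\alpha\chi_\alpha(y)\,\omega_\alpha\Big).$$
This is always a bounded diffeomorphism with $\|D\kappa^{\pm1}\|\le2$. For each $y$, the law of $\kappa(y)$ has bounded density and is supported in $B(y,1)$. To see this, condition on all the variables but one for which $\chi_\alpha(y)=1$.

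Let $h:\R\to[0,1]$ be Lipschitz, equal to $0$ below $\e$ and to $1$ above $\frac32\e$. For a unit vector $v$ of $S_0$, let $c_v$ be its geodesic, and put
$$\gamma(u)=\phi_L\,c_v(ue^{-bL}),\qquad X_v=\int_{-L^2}^{L^2}h(|\gamma'(u)|)\;h\big(\sG_H(\kappa\gamma(u))\big)\,du .$$
By thinness, ${\bf E}X_v\le C\e L^2$, where $C$ depends only on $M$.

{\em Fast curves do not return.} For $0\le l\le L$, put $\gamma_l=\phi_{-l}\circ\gamma$. By (\ref{rates}), its speed is at most $e^{-bl}$ and its acceleration is at most $Ce^{-2bl}$. Suppose that $|\gamma'(u_0)|\ge\e$. Then $|\gamma_l'(u_0)|\ge\e e^{-bl}$.

Let $c_1$ be a small constant. Given $u$ with $1\le|u-u_0|\le2L^2$, define $l\in[0,L]$ by $|u-u_0|=c_1\e e^{bl}$. Taylor's formula gives $\dist(\gamma_l(u),\gamma_l(u_0))\ge\frac12c_1\e^2$. Applying $\phi_l$, we get
$$\dist(\gamma(u),\gamma(u_0))\ge\tfrac12c_1\e^2e^l=c(\e)\,|u-u_0|^{1/b}.$$
So the parameters at which $|\gamma'|\ge\e$ and $\gamma$ lies in a given unit ball form a set of measure at most $C(\e)$.

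{\em Concentration.} Changing $\omega_\alpha$ thus changes $X_v$ by at most some $a_\alpha\le C(\e)$, and $\sum a_\alpha\le CL^2$. The bounded differences inequality \cite{McD} gives
$${\bf P}\big(X_v>{\bf E}X_v+\e L^2\big)\le\exp\Big(-\frac{2\e^2L^4}{\sum a_\alpha^2}\Big)\le e^{-c(\e)L^2}.$$

Let $v$ range over a maximal $r^2$-separated set of unit vectors. Two variables $X_v$ involve a common $\omega_\alpha$ only if the base points are at distance at most $1$. So each of the events above is independent of the family of all the others, except for $e^{O(L)}$ of them.

The Lov\'asz local lemma \cite{AS} states that finitely many events of probability at most $p$, each independent of all but $D$ of the others, can be avoided simultaneously if $ep(D+1)\le1$. It applies when $L$ is large. The $X_v$ are continuous, and the space of all $(\omega_\alpha)$ is compact. So some choice gives $X_v\le(C+1)\e L^2$ for all $v$ in the net.

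Finally, the two quantities $e^{-bL}|D\phi_Lv|$ and $\sG_H(\kappa\phi_Ly)$ are $C(H)e^{bL}$-Lipschitz on the unit tangent bundle, and $r^{3/2}e^{bL}\to0$. Given $c$, choose $v$ in the net within $r^2$ of $c'(0)$. If $c'(u)$ is within $r^{3/2}$ of a bad vector, the integrand of $X_v$ equals $1$ at $ue^{bL}$. The set of such $u$ has measure at most $e^{-bL}X_v\le(C+1)\e r$.\qed

\subsection{Convex functions}

\begin{lemme}\label{MA}
For each $\Lambda\ge1$ and $k\le d$ there is $\e_0>0$ with the following property. If $E\subset[-1,1]^k$ is compact and has measure at most $\e_0$, there is a smooth convex function $u$ on $[-1,1]^k$ such that $|u|+|\nabla u|\le1/\Lambda$, and $D^2u$ has an eigenvalue at least $\Lambda$ at each point of $E$.
\end{lemme}

\preuve
Let $\mathcal B$ be the closed ball of radius $2\sqrt k$. Choose a smooth positive function $g$ on $\mathcal B$ with $g\ge\Lambda^k$ on $E$ and $\int g\le2\Lambda^k\e_0$. By \cite{CNS}, the problem
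$$\det D^2u=g\ \hbox{ in }\mathcal B,\qquad u=0\ \hbox{ on }\partial\mathcal B$$
has a smooth convex solution. (For $k=1$, integrate twice.) Alexandrov's estimate \cite{Gu} gives $\sup|u|^k\le C\int g$. By convexity, $|\nabla u|\le C\sup|u|$ on the cube. Take $\e_0$ small.\qed

\subsection{Induction on the number of fast directions}

\begin{prop}\label{everywhere}
There is $K$ such that, for each $\theta>0$, some modified flow $G$ has loss at most $K$ and satisfies $\sG_G\le\theta$ everywhere.
\end{prop}

\preuve
Consider the following statement.

\medskip\noindent
$(I_k)$ {\em There is $K$ such that, for each $\theta>0$, some modified flow $G$ of loss at most $K$ satisfies, at each point, $\sG_G\le\theta$ or $\sigma_k(P_G)\le\theta$.}
\medskip

The statement $(I_{d+1})$ is trivial, and $(I_1)$ implies the proposition. Assume $(I_{k+1})$, with $1\le k\le d$. Let $K\ge1$ be a constant that works both there and in Proposition \ref{ssmall}. In this proof, $C$ depends only on $M$ and $K$.

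We choose, in this order:
\begin{itemize}
\item a large number $\Lambda$;
\item a number $\e\le1/\Lambda$, much smaller than the $\e_0$ of Lemma \ref{MA};
\item a modified flow $H$ from Proposition \ref{ssmall}, for this $\e$;
\item $L$ and $\kappa$ from Lemma \ref{kick}, with $r=L^2e^{-bL}\le\e$ very small;
\item a modified flow $G_0$ from $(I_{k+1})$, with $\theta=r$; let $T_0$ be its length;
\item a large time $w$.
\end{itemize}
Put $F=\phi_w\circ G_0$ and $B=e^{b(T_0+w)}$. By (\ref{rates}), for $w$ large,
$$\|DF\|\le KB,\qquad\|\nabla DF\|\le CB^2 .$$
Lemma \ref{kick} is used with the target of $F$ as its starting horosphere. We shall construct a bounded diffeomorphism $\chi$ of $S_0$ and take
$$G=H\circ\kappa\circ\phi_L\circ F\circ\chi^{-1}.$$

{\em Local pictures.} Put $\rho=r/4K$. Choose balls $B(x_\alpha,\rho/B)$ in $S_0$, of bounded multiplicity, such that the balls of half the radius cover $S_0$. Call $\alpha$ \emph{finished} if $\sG_{G_0}(x_\alpha)\le r$. For $w$ large, we then have $\sG_F\le\sG_{G_0}\le2r$ on the whole ball.

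Let $\alpha$ be unfinished, so that $\sigma_{k+1}(P_F(x_\alpha))\le r$. Use normal coordinates at $x_\alpha$, dilated by $B$, and normal coordinates at $F(x_\alpha)$. Then $F$ becomes a map $F_\alpha$ from the ball of radius $\rho$ to the ball of radius $r/2$, with
$$\|DF_\alpha\|\le2K,\qquad\|D^2F_\alpha\|\le C .$$
Choose the target coordinates so that $\R^k$ is spanned by the images of the first $k$ singular directions of $DF_\alpha(0)$. Let $\pi$ be the projection to $\R^k$. Then
\begin{equation}\label{flat}
\|(1-\pi)DF_\alpha\|\le Cr,\qquad|(1-\pi)F_\alpha|\le Cr^2 .
\end{equation}

Call a point of the target chart \emph{bad} if the unit vector along the first coordinate axis at that point is bad. Divide $[-r,r]^k$ into $\lceil1/r\rceil^k$ equal closed cubes. Let $E_\alpha$ be the union of those which contain the projection of a bad point of the image of $F_\alpha$.

By (\ref{flat}), at each point of $E_\alpha$ the first coordinate direction is within $Cr^2$ of a bad vector. Coordinate lines of length $2r$ are within $Cr^2$ of geodesics, in position and in direction. As $Cr^2\ll r^{3/2}$, Lemma \ref{kick} and Fubini's theorem show that $E_\alpha/r$ has measure at most $C\e\le\e_0$.

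Let $u_\alpha$ be the function given by Lemma \ref{MA} for $E_\alpha/r$. There are only finitely many possible sets. So we may take the $u_\alpha$ in a finite family, independent of $w$.

{\em The diffeomorphism $\chi$.} Fix a cut-off function $\eta$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. Define
$$\Phi=\sum_{\alpha\ {\rm unfinished}}\frac{r^2}{B^2}\;\eta(y/\rho)\;u_\alpha\big(\pi F_\alpha(y)/r\big),\qquad\chi(x)=\exp_x\nabla\Phi ,$$
where $y$ denotes the dilated coordinate at $x_\alpha$. Put
$$A_\alpha=\pi DF_\alpha,\qquad J=1+\sum_\alpha\eta(y/\rho)\;A_\alpha^\top\,D^2u_\alpha\,A_\alpha .$$
By convexity, $J$ is symmetric and $J\ge1$.

The terms of the Hessian of $\Phi$ which do not appear in $J-1$ contain $u_\alpha$ or $\nabla u_\alpha$ as a factor, or tend to $0$ as $w\to\infty$. So they total at most $C/\Lambda+o(1)$. Here and below, $o(1)$ refers to $w\to\infty$. Moreover $\nabla\Phi=O(1/B)$, and the Hessian is bounded independently of $w$. Identifying tangent spaces by parallel transport, we get
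\begin{equation}\label{J}
\|D\chi-J\|\le\tfrac12,\qquad\hbox{hence}\qquad\|D\chi^{-1}\|\le2 .
\end{equation}
The same bound on the inverse holds for $\exp(u\nabla\Phi)$, $0\le u\le1$. Since $S_0$ is complete and simply connected, these maps are diffeomorphisms, and $\chi$ is bounded.

Put $F'=F\circ\chi^{-1}$. At the point $\chi(x)$ we have $P_{F'}=P_F(x)\,D\chi^{-1}$ and $Q_{F'}=D\chi\,Q_F(x)$. The matrix $J$ may be large. But $P_FQ_F=e^{-(b-1)(T_0+w)}$, so $A_\alpha Q_F=o(1)$. Thus $J\,Q_F=Q_F+o(1)$, and
\begin{equation}\label{keep}
\|P_{F'}\|\le2\|P_F\|,\qquad\|Q_{F'}\|\le2\|Q_F\|+o(1),\qquad\sG_{F'}\le4\,\sG_F+o(1).
\end{equation}
In particular, the loss of $G$ is at most $C$.

{\em The gain.} Let $x\in S_0$, and choose $\alpha$ such that $x\in B(x_\alpha,\rho/2B)$. We estimate $G$ at $\chi(x)$. If $\alpha$ is finished, (\ref{keep}) gives $\sG_G\le Cr$. Otherwise, let $v$ be the unit vector along the first coordinate axis at $F(x)$. There are three cases.

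\begin{enumerate}
\item $\sG_H(\kappa\phi_LF(x))\le2\e$. Then $\sG_G\le C\e$, by submultiplicativity.

\item $|D\phi_Lv|\le2\e e^{bL}$. Then $P_{\phi_L}\circ\pi$ is within $C\e$ of a map of rank less than $k$. By (\ref{flat}), $\sigma_k(P_G)\le C(\e+r)$.

\item $v$ is bad. Then $\pi F_\alpha(y)\in E_\alpha$. So $D^2u_\alpha$ has, at the corresponding point, a unit eigenvector $q\in\R^k$ with eigenvalue at least $\Lambda$. Let $\ell$ be the covector $q^\top A_\alpha$. All the terms of $J$ are nonnegative and $\eta(y/\rho)=1$, so $J\ge1+\Lambda\,\ell^\top\ell$. Therefore
$$\|\ell J^{-1}\|^2\le\ell J^{-1}\ell^\top\le1/\Lambda .$$
By (\ref{J}), $D\chi^{-1}$ is the product of $J^{-1}$ and a matrix of norm at most $2$ on its right. Hence $\|\ell\,D\chi^{-1}\|\le2\Lambda^{-1/2}$. So the component of $P_{F'}$ along $q$ is small. By (\ref{flat}), so are its components orthogonal to $\R^k$. It follows that $\sigma_k(P_G)\le C(\Lambda^{-1/2}+r)$.
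\end{enumerate}

In all cases, $\sG_G$ or $\sigma_k(P_G)$ is at most $C\Lambda^{-1/2}$. Since $\Lambda$ is arbitrarily large, $(I_k)$ holds.\qed

\section{Proofs of the theorems}

\subsection{Proof of Theorem A}

Rescale $M$ so that its curvature lies in $[-b^2,-1]$, where $b^2=-1/\delta$.

Suppose that no model is a limit of $M$. Propositions \ref{ssmall} and \ref{everywhere} give modified flows of loss at most $K$ with $\sG_G\le\theta$ everywhere, for every $\theta>0$. Then
$$\|P_G\|\,\|Q_G\|^b\le\theta K^{b-1},$$
which is less than $1$ for $\theta$ small. Proposition \ref{metric} provides the required metric.

Suppose now that $(M,p_j)$ converges to a model. Assume that $F:M\to M'$ is a quasiisometry to a $\delta'$-pinched Hadamard manifold, with $\delta'<\delta$. The ideal boundaries are homeomorphic, so $M'$ has dimension $n$.

By \cite{K}, running the Ricci flow for a short time on a complete manifold of bounded curvature yields a bi-Lipschitz equivalent metric of bounded geometry, and changes the upper and lower curvature bounds arbitrarily little. So we may assume that $M'$ has bounded geometry, after increasing $\delta'$ slightly.

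A subsequence of $(M',F(p_j))$ then converges to a $\delta'$-pinched Hadamard manifold. By a diagonal argument on nets, $F$ induces a quasiisometry from the model to this limit. This contradicts Pansu's theorem.\qed

\subsection{Proof of Theorem \ref{closed}}

The manifold $M$ has bounded geometry and is its own only limit. So it suffices to check that a model does not cover a closed manifold. Put $m=d-k$. The Ricci curvatures of the model in the directions $x$, $t$, $y$ are
$$-(m+kb),\qquad-(m+kb^2),\qquad-b(m+kb).$$
They are distinct, so every isometry preserves $\partial_t$ up to sign. The divergence of $\partial_t$ is a positive constant, so the sign is preserved as well. A closed quotient would carry a vector field of positive divergence, which is impossible.\qed

\subsection{Proof of Theorem B}

Suppose that $M'$ has bounded geometry, is quasiisometric to $M$, and is $\delta$-pinched with $\delta=\delta_{qi}(M)$. If $\delta=-1$, then $M'$ is homothetic to $\R H^n$. Otherwise, by Theorem A, some $G_{\mu,n,\delta}$ is, up to scale, a limit of $M'$. Passing to the limit in a quasiisometry $M'\to M$, we find that $G_{\mu,n,\delta}$ is quasiisometric to a limit of $M$, that is, to $M$.

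Conversely, the infimum is attained for $\R H^n$, and for $G_{\mu,n,\delta}$ by Pansu's theorem.

Finally, X.~Xie \cite{X} proves that a negatively curved group $\R^{n-1}\rtimes_A\R$ is not quasiisometric to any finitely generated group, unless the real part Jordan form of $A$ is a multiple of the identity. So $G_{\mu,n,\delta}$ is not quasiisometric to the universal cover of a closed manifold.\qed

\end{document}
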